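\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,chngcntr,hyperref}

\title{Linear matrix factorizations via Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MF}{\mathsf{MF}}
\newcommand{\stab}{\mathsf{stab}}
\newcommand{\PN}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\length}{length}
\newcommand{\remark}{\medskip\noindent\textbf{Remark: }}
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
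\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\counterwithout{paragraph}{subsection}
\counterwithin{paragraph}{section}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a form of degree $d$ in $n$ variables over a perfect field of characteristic $p>0$. We construct a matrix $Z$ of linear forms, of size at most $(pnd)^{3n}$, such that $Z^d=W\cdot\id$. There is no condition on the degree, on the prime, or on the singularities of $W$. The classical construction of such a matrix has doubly exponential size in general.

It follows that every hypersurface over such a field carries an Ulrich sheaf of singly exponential rank. For a general hypersurface of large degree the bound is optimal up to the constant in the exponent. We also treat complete intersections and hypersurface singularities.
\end{abstract}

\section{Introduction}
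\label{sec:intro}

\paragraph{Background and motivation.} A matrix factorization of an element $W$ of a commutative ring $R$ is a pair of square matrices with $AB=BA=W\cdot\id$, see~\cite{Eisen}. For an isolated hypersurface singularity in $n$ variables the category $\MF(R,W)$ is well understood in homological terms. Dyckerhoff~\cite{Dyck} showed that it is generated by one factorization $k^\stab$, whose matrices have size $2^{n-1}$, and Tu~\cite{Tu} recovered this generator from curved Koszul duality. These results do not tell us how large a factorization of a prescribed shape has to be.

The most studied shape is the linear one. Let $W\in k[x_1,\dots,x_n]$ be a form of degree $d$. A factorization $(A,B)$ is \emph{linear} if the entries of $A$ are linear forms. The cokernels of such matrices $A$ are the Ulrich modules of the hypersurface $W=0$. A stronger structure is a \emph{linear root} of $W$, that is, a square matrix $Z$ of linear forms with
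\[ Z^d=W\cdot\id .\]
It gives the linear factorization $(Z,Z^{d-1})$, and it is the same thing as a finite dimensional representation of the generalized Clifford algebra of $W$, see~\cite{Childs,VdB}.

Linear roots always exist, by the work of Backelin, Herzog, Sanders and Ulrich~\cite{BHS,HUB}. If $W$ is a sum of $\sigma$ products of linear forms, their construction has size about $d^{\sigma}$. A general form needs $\sigma\geq\frac{1}{nd}\binom{n+d-1}{d}$ summands. The resulting matrices have size $3^{\Theta(n^2)}$ for cubics, and doubly exponential size when $d=n$. We know of no essentially smaller general bound in the literature.

The known lower bounds are far smaller. The conjecture of Buchweitz, Greuel and Schreyer~\cite{BGS} predicts a size of at least about $2^{n/2}$ for smooth hypersurfaces. For linear factorizations in characteristic zero, see~\cite{BES,LRT} and the recent exponential bounds in each fixed degree in~\cite{DRV}. For a general form, counting parameters gives a lower bound of about $d^{n/2}$ when $d$ is large. This leaves open whether the true size is singly or doubly exponential. We show that in positive characteristic it is singly exponential.

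\paragraph{Linear roots in positive characteristic.} Throughout the paper $n\geq 2$ and $d\geq 2$. Our main result is proved in Section~\ref{sec:main}.

\begin{theorem}
\label{intro:main}
Let $k$ be a perfect field of characteristic $p>0$. Every form $W\in k[x_1,\dots,x_n]$ of degree $d$ has a linear root over $k$ of size at most
\[ d^{2n}(pn^3)^{n-1}\ \leq\ (pnd)^{3n}. \]
\end{theorem}

The construction is explicit and has three steps.
\begin{description}
\item[---] Once $W$ is inverted, it becomes a sum of only $n$ products of elements of degree one. It therefore has a small $d$-th root $Y$ with poles along $W=0$.
\item[---] Since $Y^d=W$, every sufficiently high power $Y^q$ has no poles. It is a matrix of forms of degree $q$, and a $d$-th root of $W^q$.
\item[---] If $q$ is a power of $p$, there is a ring homomorphism that turns forms of degree $q$ into linear matrices and sends $W^q$ to $W\cdot\id$. We apply it to the entries of $Y^q$.
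\end{description}
The first two steps are carried out in Section~\ref{sec:poles} and are valid over any ring. The third is the subject of Section~\ref{sec:frobenius}.

\paragraph{Applications to Ulrich sheaves.} In Section~\ref{sec:ulrich} we deduce the following statement, along with a version for complete intersections.

\begin{theorem}
\label{intro:ulrich}
Let $k$ be a perfect field of characteristic $p>0$.
\begin{description}
\item[---] Every integral hypersurface of degree $d$ in $\PN^{n-1}_k$ carries an Ulrich sheaf of rank at most $d^{2n-1}(pn^3)^{n-1}$.
\item[---] Suppose that $k$ is algebraically closed, $n\geq 3$ and $d\geq pn^3$. Then the least size $m$ of a linear factorization of a general form of degree $d$ in $n$ variables satisfies
\[ d^{n/6}\leq m\leq d^{3n}. \]
\end{description}
\end{theorem}

\remark Bl\"aser, Eisenbud and Schreyer~\cite{BES} proposed the size of linear factorizations as a complexity measure for polynomials. Theorem~\ref{intro:main} shows that in a fixed positive characteristic this measure is singly exponential for all forms, including the permanent. See Corollary~\ref{cor:uc}.

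\paragraph{Applications to hypersurface singularities.} The construction allows coefficients in a ring. In Section~\ref{sec:local} this gives an effective form of the local existence theorem of~\cite{HUB}.

\begin{theorem}
\label{intro:local}
Let $k$ be a perfect field of characteristic $p>0$, and let $W$ be an element of order $d$ in $k[[x_1,\dots,x_n]]$. There is a matrix $Z$ of size at most $(pnd)^{5n}$, with entries in the maximal ideal, such that $Z^d=W\cdot\id$. Its cokernel is an Ulrich module over $k[[x_1,\dots,x_n]]/(W)$.
\end{theorem}

\paragraph{Relation to earlier work.} Two ingredients of the proof are known. The first is the addition of matrix roots by means of roots of unity, which is the mechanism of~\cite{Childs,BHS,HUB}. The second is the Ulrich bundle on a Veronese variety that comes from a product of projective lines, see~\cite{ES09} and~\cite[Section 2]{Beau}.

The use of Frobenius direct images to produce Ulrich-like modules goes back to Hanes~\cite{Hanes}. It was combined with products of projective lines by Ma~\cite{Ma} and by Iyengar, Ma and Walker~\cite{IMW}, who construct sequences of sheaves that are Ulrich in an asymptotic sense. Pine~\cite{Pine} recently used Frobenius direct images to construct Ulrich bundles on all smooth surfaces in positive characteristic.

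What we add is the root with poles and the removal of its poles. This produces a small module on a \emph{thickening} of the hypersurface, which Frobenius then carries to the hypersurface itself. The complement of the hypersurface also appears in~\cite{DRV}, where the order of $1-[\cO(-1)]$ in its Grothendieck group restricts the possible Ulrich ranks. Our matrix $Y$ is an explicit trivialization of a multiple of that class.

\paragraph{What is not proved.} We do not obtain Theorem~\ref{intro:main} in characteristic zero. The bound grows with $p$, so it cannot be transferred there by letting $p$ tend to infinity. For fixed $p$ and $d$ our bound is $\exp(O(n\log n))$, and we do not know whether it can be lowered to $\exp(O(n))$ in every degree. The lower bound conjectured in~\cite{BGS} is not addressed.

\section{Roots with poles}
\label{sec:poles}

In this section we show that all high powers of a form have small matrix roots. The coefficient ring is arbitrary. We write $\varphi$ for Euler's function.

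\begin{proposition}
\label{prop:power}
Let $K$ be a commutative ring, and let $W\in K[x_1,\dots,x_n]$ be a form of degree $d=ab$, where $a,b\geq 1$. For every integer $s\geq an(n-1)$ there is a square matrix $M$ of size $\varphi(a)a^n$, whose entries are forms of degree $sb$, such that
\[ M^a=W^s\cdot\id . \]
\end{proposition}

The case $b=1$ would suffice for the theorems of the introduction. The parameter $b$ will let us discard the $p$-part of the degree. If $a=1$ we take the $1\times 1$ matrix $W^s$. For the rest of the section we assume $a\geq 2$.

\paragraph{The universal form.} It is enough to treat the form $W=\sum_{|\alpha|=d}c_\alpha x^\alpha$ with indeterminate coefficients over $K=\Z[c_\alpha]$, because the identity $M^a=W^s\cdot\id$ can then be specialized. Let $\zeta\in\C$ be a primitive $a$-th root of unity, and put
\[ T:=\Z[\zeta][c_\alpha][x_1,\dots,x_n]. \]
This is a domain, which we grade by the degree in the $x_i$. It is a graded subring of $T[W^{-1}]$.

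Every monomial of $W^n$ has degree $nd$, so one of its exponents is at least $d$. With $u_i:=x_i^b$ we can therefore write
\[ W^n=\sum_{i=1}^n u_i^{a-1}h_i, \]
where $h_i\in T$ is homogeneous of degree $(n-1)d+b$. Put $w_i:=h_i/W^{n-1}$. Then $u_i$ and $w_i$ are homogeneous of degree $b$ in $T[W^{-1}]$, and
\begin{equation}
\label{eq:short}
W=\sum_{i=1}^n u_i^{a-1}w_i .
\end{equation}

\paragraph{A root on the complement of the hypersurface.} Consider a free $T[W^{-1}]$-module with basis $e_0,\dots,e_{a-1}$. Define operators $C_1,\dots,C_n$ and $D$ on it by
\[ C_ie_l=u_ie_{l+1}\quad(0\leq l<a-1),\qquad C_ie_{a-1}=w_ie_0,\qquad De_l=\zeta^le_l . \]
They satisfy
\[ C_i^a=u_i^{a-1}w_i\cdot\id,\qquad D^a=\id,\qquad DC_i=\zeta C_iD. \]
On the $n$-th tensor power of this module define
\[ Y_i:=D^{\otimes(i-1)}\otimes C_i\otimes\id^{\otimes(n-i)},\qquad Y:=Y_1+\cdots+Y_n . \]
Thus $Y$ is a matrix of size $a^n$ whose entries are homogeneous of degree $b$.

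\begin{lemma}
\label{lem:root}
We have $Y^a=W\cdot\id$.
\end{lemma}

\proof Let $i<j$. The factors of $Y_i$ and $Y_j$ commute in every tensor position except the $i$-th, where they are $C_i$ and $D$. Hence
\begin{equation}
\label{eq:commute}
Y_jY_i=\zeta Y_iY_j\qquad (i<j).
\end{equation}
By Lemma~\ref{lem:binomial} we get $Y^a=\sum_iY_i^a=\sum_iu_i^{a-1}w_i\cdot\id$. This equals $W\cdot\id$ by~\eqref{eq:short}. \qed

\paragraph{Removing the poles.} The next lemma bounds the pole order of the first $a$ powers of $Y$ in terms of $n$ alone.

\begin{lemma}
\label{lem:poles}
For $0\leq r<a$ the matrix $W^{n(n-1)}Y^r$ has entries in $T$.
\end{lemma}

\proof Expand $Y^r$ and reorder each term by~\eqref{eq:commute}. This writes $Y^r$ as a $\Z[\zeta]$-linear combination of the matrices
\[ Y_1^{r_1}\cdots Y_n^{r_n}=\bigotimes_{i=1}^n C_i^{r_i}D^{r_{i+1}+\cdots+r_n},\qquad r_1+\cdots+r_n=r . \]
The operator $C_i^{r_i}$ moves a basis vector by $r_i<a$ steps around a cycle of length $a$. It therefore uses the step from $e_{a-1}$ to $e_0$ at most once, and its nonzero entries are $u_i^{r_i}$ or $u_i^{r_i-1}w_i$. So each of the $n$ tensor factors has entries in $W^{-(n-1)}T$. \qed

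\noindent\textbf{Proof of Proposition~\ref{prop:power}.} Write $s=ja+r$ with $0\leq r<a$. The hypothesis on $s$ gives $j\geq n(n-1)$. By Lemma~\ref{lem:root} we have $Y^s=W^jY^r$, and by Lemma~\ref{lem:poles} this matrix has entries in $T$. They are homogeneous of degree $sb$, and $(Y^s)^a=W^s\cdot\id$.

It remains to eliminate $\zeta$. The ring $\Z[\zeta]$ is free of rank $\varphi(a)$ over $\Z$. Its regular representation extends to a homomorphism of graded $\Z[c_\alpha][x]$-algebras
\[ T\longrightarrow\Mat_{\varphi(a)}\bigl(\Z[c_\alpha][x]\bigr). \]
Applying it to every entry of $Y^s$ gives the required matrix $M$. \qed

\section{A matrix inverse of Frobenius}
\label{sec:frobenius}

\paragraph{Coefficient rings.} Let $K$ be a commutative $\F_p$-algebra. We say that $K$ has \emph{$p$-degree $\delta$} if the Frobenius map $c\mapsto c^p$ makes $K$ a free module of rank $p^\delta$ over itself. For any power $q$ of $p$, the map $c\mapsto c^q$ then makes $K$ free of rank $q^\delta$. A perfect field $k$ has $p$-degree $0$. The ring $k[[t_1,\dots,t_\delta]]$ has $p$-degree $\delta$, a basis being the monomials with all exponents less than $p$.

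Let $R:=K[x_1,\dots,x_n]$, and let $R^{(q)}:=\bigoplus_{t\geq 0}R_{qt}$ be its $q$-th Veronese subring. Raising to the $q$-th power is a ring homomorphism
\[ \Phi:R\longrightarrow R^{(q)},\qquad \Phi(g)=g^q . \]
The following proposition says that $\Phi$ has a degree preserving left inverse once matrices are allowed. It restates the construction of Ulrich bundles on Veronese varieties in~\cite{ES09,Beau} in the form we need, and we include the proof.

\begin{proposition}
\label{prop:rho}
Let $K$ have $p$-degree $\delta$, let $q$ be a power of $p$, and put $\nu:=(n-1)!\,q^{n-1+\delta}$. There is a ring homomorphism
\[ \rho:R^{(q)}\longrightarrow\Mat_\nu(R) \]
which maps $R_{qt}$ into $\Mat_\nu(R_t)$ for all $t$, and satisfies $\rho(g^q)=g\cdot\id$ for all $g\in R$.
\end{proposition}

\paragraph{A free module.} The homomorphism $\rho$ will be the action of $R^{(q)}$ on a suitable module. We first construct this module over the prime field. In a graded $R^{(q)}$-module we let $R_{qt}$ act in degree $t$.

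\begin{lemma}
\label{lem:free}
Let $K=\F_p$. There is a graded $R^{(q)}$-module $U$ which, as an $R$-module through $\Phi$, is free on $(n-1)!\,q^{n-1}$ generators of degree zero.
\end{lemma}

\proof Put $N:=n-1$, and view $\PN^N$ as the space of binary forms of degree $N$. Multiplication of $N$ linear forms defines a morphism
\[ \pi:(\PN^1)^N\longrightarrow\PN^N,\qquad \pi^*\cO(1)=\cO(1,\dots,1). \]
It is finite, because $\pi^*\cO(1)$ is ample. Consider the line bundle $L:=\cO(q-1,2q-1,\dots,Nq-1)$ and the graded $R^{(q)}$-module
\[ U:=\bigoplus_{t\geq 0}U_t,\qquad U_t:=H^0\bigl((\PN^1)^N,L\otimes\pi^*\cO(qt)\bigr). \]
On the $j$-th factor the bundle $L\otimes\pi^*\cO(qt)$ has degree $q(t+j)-1$. The K\"unneth formula gives
\begin{equation}
\label{eq:hilbert}
\dim U_t=\prod_{j=1}^Nq(t+j)=N!\,q^N\binom{t+N}{N}\qquad(t\geq 0).
\end{equation}

Let $\psi$ be the composition of $\pi$ with the finite morphism $(x_1:\cdots:x_n)\mapsto(x_1^q:\cdots:x_n^q)$, and put $\cG:=\psi_*L$. Since $\psi$ is finite and $\psi^*\cO(1)=\pi^*\cO(q)$, we have
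\[ H^i(\PN^N,\cG(t))=H^i\bigl((\PN^1)^N,L\otimes\pi^*\cO(qt)\bigr) \]
for all $i$ and $t$. In particular $U=\bigoplus_{t\geq 0}H^0(\cG(t))$. Multiplication by $x_i$ on the right hand side corresponds to the action of $x_i^q$ on $U$. Over $\F_p$ this is the $R$-module structure defined by $\Phi$.

For $t=-j$ with $1\leq j\leq N$, the $j$-th factor of $L\otimes\pi^*\cO(qt)$ is $\cO(-1)$. Hence $\cG(-j)$ has no cohomology at all, and $\cG$ is $0$-regular. For a $0$-regular coherent sheaf the multiplication map $R_t\otimes H^0(\cG)\to H^0(\cG(t))$ is surjective for every $t\geq 0$, by~\cite[Lecture 14]{Mum}. By~\eqref{eq:hilbert} its source and target have the same dimension. Therefore $R\otimes U_0\to U$ is an isomorphism. \qed

\noindent\textbf{Proof of Proposition~\ref{prop:rho}.} Let $U$ be the module of Lemma~\ref{lem:free}. Then $U_K:=K\otimes_{\F_p}U$ is a graded module over $R^{(q)}=K\otimes_{\F_p}\F_p[x]^{(q)}$. The map $\Phi$ is the tensor product of the $q$-th power maps of $K$ and of $\F_p[x]$. The first makes $K$ free of rank $q^\delta$, and the second makes $U$ free of rank $(n-1)!\,q^{n-1}$. So $U_K$, viewed as an $R$-module through $\Phi$, has a basis of $\nu$ elements of degree zero.

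The ring $R^{(q)}$ is commutative and contains $\Phi(R)$, so its elements act $R$-linearly on $U_K$. Let $\rho$ record their matrices in this basis. An element of $R_{qt}$ sends each basis element to degree $t$, so its matrix has entries in $R_t$. The element $g^q=\Phi(g)$ acts as multiplication by $g$, by the definition of the $R$-module structure. \qed

\begin{example}
Let $K=\F_2$, $n=2$ and $q=2$. Then $U$ is the space of polynomials of odd degree in $x_1,x_2$, with basis $x_1,x_2$, and
\[ \rho(x_1^2)=x_1\cdot\id,\qquad\rho(x_2^2)=x_2\cdot\id,\qquad
\rho(x_1x_2)=\begin{pmatrix}0&x_2\\ x_1&0\end{pmatrix}. \]
\end{example}

\section{Linear roots}
\label{sec:main}

\paragraph{The general statement.} We now combine the two constructions. Several forms can be treated at once, and the Frobenius step is needed only once for all of them.

\begin{theorem}
\label{thm:general}
Let $K$ be an $\F_p$-algebra of $p$-degree $\delta$. Let $W_1,\dots,W_c\in K[x_1,\dots,x_n]$ be forms of positive degrees $d_1,\dots,d_c$, and let $a_j$ be the largest divisor of $d_j$ prime to $p$. Let $q$ be a power of $p$ with $q\geq d_jn(n-1)$ for all $j$. Then there are pairwise commuting matrices $Z_1,\dots,Z_c$ of linear forms, of size
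\begin{equation}
\label{eq:size}
m=(n-1)!\;q^{n-1+\delta}\prod_{j=1}^c\varphi(a_j)\,a_j^n,
\end{equation}
such that $Z_j^{d_j}=W_j\cdot\id$ for all $j$.
\end{theorem}

\proof Write $d_j=a_jb_j$. Both $b_j$ and $q$ are powers of $p$, and $b_j\leq q$. So $s_j:=q/b_j$ is an integer, and $s_j\geq a_jn(n-1)$. Proposition~\ref{prop:power} provides a matrix $M_j$ of size $\varphi(a_j)a_j^n$ with entries in $R_{s_jb_j}=R_q$ such that $M_j^{a_j}=W_j^{s_j}\cdot\id$. Raising this to the power $b_j$ gives
\[ M_j^{d_j}=W_j^q\cdot\id . \]
Put $\widetilde M_j:=\id\otimes\cdots\otimes M_j\otimes\cdots\otimes\id$, with $M_j$ in the $j$-th of $c$ positions. These matrices have size $\mu:=\prod_j\varphi(a_j)a_j^n$ and entries in $R_q$. They commute with each other and satisfy the same equations as the $M_j$.

Applying the homomorphism $\rho$ of Proposition~\ref{prop:rho} to each entry defines a ring homomorphism
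\[ \Mat_\mu(R^{(q)})\longrightarrow\Mat_{\mu\nu}(R). \]
Let $Z_j$ be the image of $\widetilde M_j$. The matrices $Z_j$ commute, and their entries lie in $R_1$. Finally $Z_j^{d_j}$ is the image of $W_j^q\cdot\id$, which is $W_j\cdot\id$. \qed

\paragraph{The size of a single root.} Take $c=1$, and let $q$ be the least power of $p$ with $q\geq dn(n-1)$. Then $q\leq pdn^2$. We also have $(n-1)!\leq n^{n-1}$ and $\varphi(a_1)a_1^n\leq d^{n+1}$. Thus~\eqref{eq:size} gives
\begin{equation}
\label{eq:bound}
m\ \leq\ d^{n+1}n^{n-1}(pdn^2)^{n-1+\delta}\ =\ d^{2n}(pn^3)^{n-1}(pdn^2)^\delta .
\end{equation}
For $\delta=0$ this proves Theorem~\ref{intro:main}. Note that $d$ divides $m$, since $a_1$ divides $a_1^n$ and $b_1$ divides $q^{n-1}$.

\begin{example}
For cubics in characteristic two a smaller $q$ works, and the mechanism is easy to see. Write $W=\sum_{i=1}^nx_iW_i$ with quadrics $W_i$. Then $W^2=\sum_ix_i^2W_i^2$, and hence
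\[ W^4=\sum_{i=1}^n(Wx_i)^2\cdot W_i^2 . \]
The forms $Wx_i$ and $W_i^2$ have degree four. Applying $\rho$ with $q=4$ gives
\[ W\cdot\id=\sum_{i=1}^n\rho(Wx_i)^2\,\rho(W_i^2). \]
So every cubic is a sum of $n$ products of commuting linear matrices, whereas a general cubic needs on the order of $n^2$ products of linear forms.
\end{example}

\section{Ulrich sheaves}
\label{sec:ulrich}

In this section $k$ is a perfect field of characteristic $p>0$, and $R=k[x_1,\dots,x_n]$.

\paragraph{Hypersurfaces and complete intersections.} Let $X\subset\PN^{n-1}$ be a subscheme of pure codimension $c$. A coherent $\cO_X$-module with support $X$ is an \emph{Ulrich sheaf} if it has a resolution on $\PN^{n-1}$ of the form
\[ 0\to\cO(-c)^{\beta_c}\to\cdots\to\cO(-1)^{\beta_1}\to\cO^{\beta_0}, \]
see~\cite{ES03}. If $X$ is smooth, such a sheaf is locally free by the Auslander--Buchsbaum formula.

\begin{corollary}
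\label{cor:ci}
Let $X\subset\PN^{n-1}_k$ be defined by a regular sequence of forms $W_1,\dots,W_c$ of degrees $d_1,\dots,d_c\leq d$, where $c<n$. Let $a_j$ be the part of $d_j$ prime to $p$. Then $X$ carries an Ulrich sheaf with
\[ \beta_0\ \leq\ (pdn^3)^{n-1}\prod_{j=1}^ca_j^{n+1}. \]
If $X$ is integral, the rank of this sheaf is $\beta_0/(d_1\cdots d_c)$.
\end{corollary}

\proof Apply Theorem~\ref{thm:general} with the least power $q\geq dn(n-1)$ of $p$. The size $m$ in~\eqref{eq:size} then satisfies the stated bound. The commuting matrices $Z_j$ make $R^m$ a finitely generated graded module over $R[z_1,\dots,z_c]$. The elements $z_j^{d_j}$ act as $W_j$, so they form a regular sequence on this module. A sequence of homogeneous elements of positive degree is regular on a finitely generated graded module if and only if a sequence of their powers is. Hence $z_1,\dots,z_c$ is regular on $R^m$.

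The Koszul complex of the $Z_j$ is therefore a free resolution of
\[ E:=R^m/(Z_1R^m+\cdots+Z_cR^m), \]
with $i$-th term $R(-i)^{m\binom ci}$. Each $W_j=Z_j^{d_j}$ annihilates $E$. At any point of $X$ the $Z_j$ specialize to commuting nilpotent matrices, whose images cannot span the whole space. So the associated sheaf has support $X$, and it is Ulrich with $\beta_0=m$. The Hilbert series of $E$ is $m/(1-t)^{n-c}$. Its multiplicity is thus $m$, which gives the rank when $X$ is integral. \qed

For $c=1$ we obtain the first part of Theorem~\ref{intro:ulrich}.

\remark If all the degrees $d_j$ are powers of $p$, the bound does not depend on the number of equations.

\paragraph{Optimality.} The lower bound in Theorem~\ref{intro:ulrich} is the usual count of parameters, compare~\cite{BES}. It holds in any characteristic.

\begin{proposition}
\label{prop:count}
Let $k$ be algebraically closed and $n\geq 3$. If a general form of degree $d$ in $n$ variables has a linear factorization of size $m$, then
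\[ nm^2\geq\binom{n+d-1}{d}. \]
\end{proposition}

\proof Since $n\geq 3$, a general form $W$ is irreducible. If $(A,B)$ is a linear factorization of $W$ of size $m$, then $\det A$ divides $W^m$ and has degree $m$. So $m=rd$ for an integer $r\geq 1$, and after rescaling a row of $A$ we have $\det A=W^r$.

The determinants of linear matrices of size $m$ lie in a closed subset of $R_m$ of dimension at most $nm^2$. The morphism $R_d\to R_m$ given by $W\mapsto W^r$ has finite fibers. The preimage of that subset is therefore closed of dimension at most $nm^2$. If $nm^2<\dim R_d$, it is a proper closed subset. Only finitely many $m$ satisfy this inequality, and a general form avoids all the corresponding subsets. \qed

We can now finish the proof of Theorem~\ref{intro:ulrich}. Assume $n\geq 3$ and $d\geq pn^3$. Theorem~\ref{intro:main} gives $m\leq d^{2n}d^{n-1}\leq d^{3n}$. In the other direction, $\binom{n+d-1}{d}\geq d^{n-1}/(n-1)!$ and $n!\leq n^n\leq d^{n/3}$. So Proposition~\ref{prop:count} gives
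\[ m^2\ \geq\ \frac{d^{n-1}}{n!}\ \geq\ d^{2n/3-1}\ \geq\ d^{n/3}. \]

\paragraph{Ulrich complexity.} Following~\cite{BES}, the \emph{Ulrich complexity} $\uc(W)$ of a nonzero form $W$ is the least $r\geq 1$ for which there is a linear factorization $(A,B)$ of $W$ with $\det A=W^r$.

\begin{corollary}
\label{cor:uc}
Every nonzero form $W\in R$ of degree $d$ satisfies
\[ \uc(W)\leq d^{2n-1}(pn^3)^{n-1}. \]
In particular, for $\ell\geq 2$ the permanent of an $\ell\times\ell$ matrix of indeterminates has Ulrich complexity at most $(p\ell^8)^{\ell^2}$ over every field of characteristic $p$.
\end{corollary}

\proof Let $Z$ be the linear root constructed in Section~\ref{sec:main}. Its size $m$ is divisible by $d$, and $(\det Z)^d=W^m$. The rational function $\det Z/W^{m/d}$ is thus a root of unity, so it is a constant. Dividing one row of $Z$ by this constant, and multiplying the corresponding column of $Z^{d-1}$ by it, gives a linear factorization with $\det A=W^{m/d}$. The first claim now follows from~\eqref{eq:bound}. For the second, take $k=\F_p$, $n=\ell^2$ and $d=\ell$, and extend scalars. \qed

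\remark The construction of~\cite{BHS}, applied to Ryser's formula for the permanent, gives a bound of about $\ell^{2^\ell}$. The same construction shows that a large Ulrich complexity forces a large number of summands in any expression of $W$ as a sum of products of linear forms. By Corollary~\ref{cor:uc}, over $k$ this argument can never force more than $O(n\log(pnd)/\log d)$ summands.

\section{The local case}
\label{sec:local}

\paragraph{Roots with entries in an ideal.} Herzog, Ulrich and Backelin~\cite{HUB} showed that an element of $I^d$ factors as a product of $d$ matrices with entries in $I$. We bound the size of such a factorization.

\begin{proposition}
\label{prop:ideal}
Let $K$ be an $\F_p$-algebra of $p$-degree $\delta$, let $I\subset K$ be an ideal with $n$ generators, and let $W\in I^d$. There is a matrix $Z$ with entries in $I$, of size at most $d^{2n}(pn^3)^{n-1}(pdn^2)^\delta$, such that $Z^d=W\cdot\id$.
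\end{proposition}

\proof Let $g_1,\dots,g_n$ generate $I$. Then $W=F(g_1,\dots,g_n)$ for some form $F\in K[y_1,\dots,y_n]$ of degree $d$. By Theorem~\ref{thm:general} and~\eqref{eq:bound}, the form $F$ has a linear root of the stated size. Substitute $g_i$ for $y_i$ in it. \qed

\paragraph{Ulrich modules over hypersurface singularities.} A nonzero maximal Cohen--Macaulay module over a local ring is called an \emph{Ulrich module} if its minimal number of generators equals its multiplicity.

\medskip
\noindent\textbf{Proof of Theorem~\ref{intro:local}.} Apply Proposition~\ref{prop:ideal} to $K=k[[x_1,\dots,x_n]]$ and its maximal ideal $\fm$. Here $\delta=n$, so we obtain a matrix $Z$ with entries in $\fm$ and $Z^d=W\cdot\id$, of size
\[ m\ \leq\ d^{2n}(pn^3)^{n-1}(pdn^2)^n\ \leq\ (pnd)^{5n}. \]
The module $E:=\coker Z$ is annihilated by $W$ and has projective dimension one over $K$. Hence it is maximal Cohen--Macaulay over $K/(W)$. It needs exactly $m$ generators, because the entries of $Z$ lie in $\fm$.

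For a prime element $g\in K$, the length of $E$ localized at $(g)$ is the exponent of $g$ in $\det Z$. The associativity formula for multiplicities therefore gives
\[ e(E)=\sum_{(g)}\length(E_{(g)})\cdot\ord(g)=\ord(\det Z). \]
Since $(\det Z)^d=W^m$ and $\ord W=d$, we get $e(E)=m$. So $E$ is an Ulrich module. \qed

\appendix
\section{Sums of skew-commuting operators}
\label{sec:appendix}

For completeness we prove the classical identity used in Lemma~\ref{lem:root}, compare~\cite{Childs,BHS}.

\begin{lemma}
\label{lem:binomial}
Let $\zeta\in\C$ be a primitive $a$-th root of unity. Let $Y_1,\dots,Y_n$ be elements of an associative $\Z[\zeta]$-algebra with $Y_jY_i=\zeta Y_iY_j$ for $i<j$. Then
\[ (Y_1+\cdots+Y_n)^a=Y_1^a+\cdots+Y_n^a . \]
\end{lemma}

\proof The elements $u=Y_1+\cdots+Y_{n-1}$ and $v=Y_n$ satisfy $vu=\zeta uv$. By induction on $n$ it is enough to show that $(u+v)^a=u^a+v^a$. Expanding and reordering gives
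\[ (u+v)^a=\sum_{i=0}^aG_{a,i}(\zeta)\,u^iv^{a-i}, \]
where $G_{a,i}\in\Z[t]$ is the Gaussian binomial coefficient. It is determined by
\[ G_{a,i}(t)\prod_{l=1}^i(1-t^l)=\prod_{l=0}^{i-1}(1-t^{a-l}). \]
Let $0<i<a$ and set $t=\zeta$. The right hand side vanishes, because it contains the factor $1-\zeta^a$. The product on the left is a nonzero element of the domain $\Z[\zeta]$. Hence $G_{a,i}(\zeta)=0$, and only the terms $i=0$ and $i=a$ remain. \qed

\end{document}
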